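# Cut points in boundaries of quasi-cobounded hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study global cut points in the boundary of a proper hyperbolic space on which uniform quasiisometries act coboundedly. If the boundary is connected and has a cut point, then it contains a parabolic point with countable orbit, and the quasiisometries cannot be chosen to form a discrete family. In particular, the boundary of a one-ended hyperbolic approximate group has no global cut point and is locally connected. An example shows that, with no further hypothesis, cut points can occur and can be dense. The proofs use neither real trees nor accessibility.

## 0 Introduction

This paper concerns global cut points in boundaries of hyperbolic spaces, and the amount of symmetry needed to exclude them.

Bestvina and Mess [BeM] showed that the boundary of a one-ended hyperbolic group is locally connected if it has no global cut point (see also [HrR]). Bowditch [Bo1] excluded such points for strongly accessible groups, and Swarup [Swa], building on [Bo2, L], removed the accessibility hypothesis. The theory was extended to certain convergence groups in [Bo3]. Dasgupta and Hruska [DaH] proved that a connected boundary of any relatively hyperbolic pair is locally connected, with only parabolic cut points. These general results pass through an action on a real tree, the Rips machine [BeF], and an accessibility theorem. They need a group at every stage. Our aim is to do without one.

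Let $X$ be an unbounded proper geodesic hyperbolic space with basepoint $o$. A *$k$-quasiisometry* is one whose multiplicative, additive and density constants are at most $k$. A *cobounded family* is a set, $\Lambda$, of $k$-quasiisometries of $X$, for some fixed $k$, such that $\Lambda o$ is $k$-dense. If there is one, $X$ is *quasi-cobounded*, in the terminology of [CHT]. We call $\Lambda$ *discrete* if, for all $n$ and $R$, the products of $n$ elements of $\Lambda$ or their quasi-inverses which move $o$ at most $R$ induce only finitely many homeomorphisms of $\partial X$.

A group acting geometrically is a discrete cobounded family. So is a hyperbolic approximate group in the sense of Cordes, Hartnick and Tonić [CHT], acting by quasiisometries on the associated space. We show (Theorem 7.2):

**Theorem.** *If $X$ admits a discrete cobounded family and $\partial X$ is connected, then $\partial X$ has no global cut point, and is linearly connected. In particular, this holds for every one-ended hyperbolic approximate group.*

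For groups, this gives a new proof of Swarup's theorem, and so of the main theorem of [Bo1]. To our knowledge, the statement for approximate groups is new.

One would like to drop discreteness altogether. There is a known exception: the millefeuille spaces of [CCMT] include homogeneous examples whose boundary is connected and has exactly one cut point [Co]. It is natural to hope that there can never be more than one. This is false (Theorem 8.1):

**Theorem.** *For every $\epsilon>0$, there is a proper CAT$(-1)$ space on which the $(1+\epsilon)$-bilipschitz homeomorphisms form a cobounded family, and whose boundary is connected, is not locally connected, and has a dense set of global cut points.*

What survives in general is a link between cut points and parabolicity. We call $\xi\in\partial X$ *parabolic* if there are $k$ and a sequence of $k$-quasiisometries, $h_n$, fixing $\xi$, with $h_no\to\xi$ and $h_n^{-1}o\to\xi$. We call it a *cusp* if, in addition, its orbit under the group of all quasiisometries is countable. We show (Theorem 6.2):

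**Theorem.** *If $X$ is quasi-cobounded, and $\partial X$ is connected and has a global cut point, then $\partial X$ has a cusp.*

We do not prove that every cut point is itself a cusp. The remaining question is stated at the end of Section 8. Nor do we treat the relative case.

The argument runs as follows. A cut point determines a 1-cocycle on $X$. If infinitely many of these run parallel, their common part is a large finite cochain, whose coboundary is concentrated where they diverge. Either the places of divergence are spread along a horosphere, which gives a cusp, or they form small clusters. In the second case, the intervening cut points force each cluster to be cohomologically trivial, and this contradicts one-endedness. The picture of parallel leaves comes from the Rips machine, though none of its results are used. The ordering of cut points is the usual one, as in [Bo2, Swe].

Section 1 fixes conventions, and Section 2 attaches to each point of $X$ a finite amount of information about cut points. Section 3 gives two criteria for parabolicity. Sections 4 and 5 apply them to finite and to dense intervals of cut points, and Section 6 completes the main argument. Local connectedness is deduced in Section 7. The example is in Section 8.

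## 1 Quasi-cobounded spaces

In Sections 1–7, $\Lambda$ is a cobounded family on $X$, and $Z=\partial X$ is connected. We use the basic geometry of hyperbolic spaces freely [BrH, BuS].

Since $X$ is proper and quasi-cobounded, a sufficiently separated net has boundedly many points in any ball of given radius. All our notions are quasiisometry invariant, so we replace $X$ by a Rips graph of such a net. Thus $X$ is a connected hyperbolic graph of bounded degree. Filling each 3-cycle with a triangle makes it simply connected, and each edge loop then bounds a 2-chain within a distance depending only on its length. Points of $X$ will be vertices.

Moving the midpoints of long geodesics to $o$ shows that $X$ contains a biinfinite geodesic. So $Z$ is a nondegenerate continuum, and $X$ is one-ended.

We write $(x|y)_u$ for the Gromov product. A *centre* of three points of $X\cup Z$ is a vertex uniformly close to the three geodesics joining them. A $k$-quasiisometry preserves centres up to bounded error, and distorts Gromov products at most affinely, with constants depending on $k$.

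Let $\Gamma$ be the group of homeomorphisms of $Z$ induced by quasiisometries. Let $\Gamma_k$ consist of those $g$ for which $g$ and $g^{-1}$ are induced by $k$-quasiisometries. Every vertex is near a centre of an ideal triangle, so the boundary map determines a $k$-quasiisometry up to an error bounded in terms of $k$. We fix a representative of each $g$ with $k$ least, and write $gu$ for the image of a vertex. The estimate on Gromov products gives two standard facts.

**(A)** The set $\{g\in\Gamma_k : d(go,o)\le k\}$ is relatively compact in $\mathrm{Homeo}(Z)$.

**(B)** If $g_n\in\Gamma_k$, $g_no\to\zeta\in Z$ and $g_n^{-1}o\to\eta$, then $g_n\to\zeta$ uniformly on compact subsets of $Z\setminus\{\eta\}$.

We regard $\Lambda$ as a subset of some $\Gamma_{k_0}$. For each vertex $u$, we choose $g_u\in\Lambda$ with $d(g_uo,u)\le k_0$. The map $u\mapsto g_u$ is boundedly many to one.

Chains and cochains have coefficients in $\mathbb Z/2$, and are identified with their supports.

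**Lemma 1.1.** *A biinfinite geodesic crosses any finite 1-cocycle an even number of times.*

*Proof.* The cocycle is $\delta U$ for some set of vertices $U$. Since $X$ is one-ended, $U$ or its complement is finite. ∎

**Lemma 1.2.** *For each $D$, there is some $R\ge D$ with the following property. If $\phi$ is a finite 1-cochain and $\delta\phi$ is supported in a ball $B(v,D)$, then $\delta\phi=\delta\phi'$ for some $\phi'$ supported in $B(v,R)$.*

*Proof.* Let $X_{v,r}$ be the subcomplex spanned by the vertices outside $B(v,r)$. We claim that $R$ can be chosen so that every 1-cycle in $X_{v,R-1}$ is homologous, in $X_{v,D}$, to cycles arbitrarily far from $v$. Granted this, $\phi$ vanishes on all cycles in $X_{v,R-1}$, since it is finite and is a cocycle on $X_{v,D}$. It therefore agrees on $X_{v,R-1}$ with some $\delta f$, and we put $\phi'=\phi+\delta f$.

For any $D'$, the group $H_1(X_{o,D'})$ is finite, being a quotient of $H_2(X,X_{o,D'})$. The images in it of the groups $H_1(X_{o,r})$ are thus constant from some value of $r$ onwards. This is the claim for $v=o$, with $D'$ in place of $D$.

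We transport this by $g_v$. A quasiisometry acts on 1-chains by sending each edge to a geodesic between the images of its endpoints. Since short loops bound nearby, the boundary of a 2-chain is sent to the boundary of a 2-chain near its image. For the same reason, a cycle $\gamma$ is homologous to $g_v(g_v^{-1}\gamma)$ near $\gamma$. Choose $D'$ so that 2-chains in $X_{o,D'}$ are sent by $g_v$ into $X_{v,D}$, and take $r$ as above. Then choose $R$ so large that $g_v^{-1}$ sends cycles of $X_{v,R-1}$ into $X_{o,r}$, and the homology between $\gamma$ and $g_v(g_v^{-1}\gamma)$ lies in $X_{v,D}$. These choices do not depend on $v$. ∎

## 2 Cut points and states

In this section, we record how the vertices of $X$ lie in relation to the cut points of $Z$.

Let $p$ be a cut point. A *half* at $p$ is a proper closed set $A\ni p$ such that $A\setminus\{p\}$ is open and non-empty. Then $A^*=(Z\setminus A)\cup\{p\}$ is also a half. Halves are connected. A *branch* at $p$ is the union of $\{p\}$ with a quasicomponent of $Z\setminus\{p\}$. It is the intersection of the halves at $p$ which contain it, and so is closed.

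**Lemma 2.1.** *Let $p\ne q$ be cut points. Let $E$ be the branch at $p$ containing $q$, and $E'$ the branch at $q$ containing $p$. Then $Z\setminus E\subseteq E'\setminus\{q\}$. In particular, every branch at $p$ other than $E$ lies in $E'\setminus\{q\}$.*

*Proof.* A point outside $E$ lies in a half at $p$ which misses $q$. This half is a connected subset of $Z\setminus\{q\}$ containing $p$. ∎

For the rest of this section, and in Sections 4 and 5, we assume that $Z$ has at least two cut points, say $p$ and $q$. A half at $p$ missing $q$ is disjoint from a half at $q$ missing $p$. Let $u\to\zeta\in Z$. By (B), along a subsequence, the images under $g_u$ of one of these two halves converge to $\zeta$. Hence every non-empty open subset of $Z$ contains a half.

Choose disjoint halves $T_1',T_2',T_3'$, halves $T_i\subseteq\operatorname{int}T_i'$, and points $x_i\in\operatorname{int}T_i$. By a *triple*, we mean one of the form $(gx_1,gx_2,gx_3)$ with $g\in\Gamma$. A set *carries* a triple if it contains at least two of its points. Two triples are equivalent if they are carried by the same halves, and a *state* is an equivalence class. Let $\omega_0$ be the state of $(x_1,x_2,x_3)$.

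**Lemma 2.2.** *Each state is carried by exactly one of any pair $A,A^*$. The stabiliser of $\omega_0$ is open in $\Gamma$, for the uniform topology. There are countably many states.*

*Proof.* Let $A$ be a half at $p$. If $p$ lies in no $T_i$, then each $T_i$ lies in $A\setminus\{p\}$ or in $A^*\setminus\{p\}$. If $p\in T_1$, say, then the connected set $(T_1')^*$ misses $p$ and contains $T_2\cup T_3$. In either case, two of the $T_i$ lie together in $A\setminus\{p\}$ or in $A^*\setminus\{p\}$.

This gives the first statement. It also shows that $g\omega_0=\omega_0$ whenever $gx_i\in T_i$ for all $i$, which gives the second. The third follows since $\Gamma$ is second countable. ∎

A branch at $p$ carries a triple if and only if every half at $p$ containing it does. So it makes sense to say that a branch carries a state, and at most one branch at $p$ carries a given state. By Lemma 2.1, for each state there is at most one cut point at which no branch carries it.

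Given states $\alpha,\beta$, let $I(\alpha,\beta)$ be the set of cut points, $p$, at which $\alpha$ and $\beta$ are carried by distinct branches. We denote these by $E_p^-$ and $E_p^+$ respectively. For a state $\omega$, we write $\omega<p$ if $E_p^-$ carries $\omega$, and $\omega>p$ if $E_p^+$ does.

**Lemma 2.3.** *The set $I(\alpha,\beta)$ is linearly ordered by putting $p<q$ if $q\in E_p^+\setminus\{p\}$, or equivalently $p\in E_q^-\setminus\{q\}$. If $p<q$, then $E_p^-\subseteq E_q^-\setminus\{q\}$ and $E_q^+\subseteq E_p^+\setminus\{p\}$, and every state satisfies $\omega>p$ or $\omega<q$.*

*Proof.* Let $p\neq q$ lie in $I(\alpha,\beta)$, and let $E,E'$ be as in Lemma 2.1. If $E$ were neither of $E_p^\pm$, then $E'$ would carry both $\alpha$ and $\beta$. If $E=E_p^+$, then $E'$ carries $\alpha$, so $E'=E_q^-$. Similarly, $E=E_p^-$ implies $E'=E_q^+$. The inclusions, and hence transitivity, follow from Lemma 2.1. Finally, if $E_p^+$ does not carry a triple, then two of its points lie outside $E_p^+$, and so in $E_q^-$. ∎

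Note that $E_p^-\cap E_q^+=\emptyset$ when $p<q$.

For a vertex $u$, put
$$S_k(u)=\{g\omega_0 : g\in\Gamma_k,\ d(go,u)\le k\},\qquad m(u)=g_u\omega_0 .$$
Fix $k_1$ so that $m(v)\in S_{k_1}(u)$ whenever $d(u,v)\le1$. Given sets of states $\mathcal A,\mathcal B$, let $W_k(\mathcal A,\mathcal B)$ be the set of vertices $u$ such that $S_k(u)$ meets both. In this notation, a half or branch stands for the set of states which it carries.

**Lemma 2.4.**

1. *Given $j,k$, there is some $l$ such that $hS_k(u)\subseteq S_l(v)$ whenever $h\in\Gamma_j$ and $d(hu,v)\le j$.*
2. *For each $k$, the sets $g_u^{-1}S_k(u)$ all lie in one finite set of states.*
3. *Let $E$ be a half or a branch. The set of $u$ for which $E$ carries some element of $S_k(u)$ accumulates only in $E$.*

*Proof.* Part (1) is immediate. It reduces (2) to the finiteness of $S_l(o)$, which follows from (A) and Lemma 2.2. For (3), suppose $g_n\in\Gamma_k$ and $g_no\to\zeta$. By (B), along a subsequence, at least two of the points $g_nx_i$ converge to $\zeta$. ∎

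In particular, if $E,E'$ are disjoint branches, then $W_k(E,E')$ is finite. We shall use the following uniform version, which follows from (1) and (3).

**(C)** Given $k$ and a finite set of pairs of disjoint branches, there is a bound on the diameter of $W_k(E,E')$ valid whenever $g_u^{-1}(E,E')$ belongs to that set for some $u$.

For a half $A$ at $p$, write $\hat A=\{u : A\text{ carries }m(u)\}$. By (3), $\hat A$ contains all vertices near any point of $A\setminus\{p\}$, and none near any point of $A^*\setminus\{p\}$.

## 3 Parabolic points

In this section, we give two conditions, each of which implies both that a point is parabolic and that $\Lambda$ is not discrete.

**Lemma 3.1.** *Let $Y\subseteq X$ and $\xi\in Z$. Suppose that $\{g_u^{-1}\xi : u\in Y\}$ is finite, and that $|Y\cap B(o,r)|/r$ is unbounded for $r\geq 1$. Then $\xi$ is parabolic, and $\Lambda$ is not discrete.*

*Proof.* Passing to a subset, we can suppose that $g_u^{-1}\xi=\eta$ for all $u\in Y$. Let $\rho,\sigma$ be rays from $o$ to $\xi,\eta$.

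For $u\in Y\cap B(o,r)$, the path $g_u\sigma$ is a uniform quasigeodesic from near $u$ to $\xi$. So there are integers $C,C'$, independent of $r$ and $u$, such that the image under $g_u$ of $w=\sigma(Cr)$ is uniformly close to $\rho([0,C'r])$. Some vertex $v$ of $\rho$ is thus uniformly close to $g_uw$ for at least $|Y\cap B(o,r)|/(C'r+1)$ values of $u$. The corresponding elements $g_v^{-1}g_ug_w$ move $o$ a distance bounded independently of $r$. Their number is unbounded as $r$ varies, so $\Lambda$ is not discrete.

Suppose there were some $D$ such that, for all $u,u'\in Y$, a centre of $(u,u',\xi)$ lay within $D$ of $u$ or $u'$. Take the point of $Y\cap B(o,r)$ which is furthest from $\xi$, as measured by a Busemann function. All of $Y\cap B(o,r)$ would lie uniformly close to a ray from that point to $\xi$, giving linear growth.

There are therefore pairs $u_n,u_n'\in Y$ whose centre with $\xi$ is further and further from both. The element $h_n=g_{u_n}^{-1}g_{u_n'}$ fixes $\eta$, and the centre of $(o,h_no,\eta)$ is far from both $o$ and $h_no$. Hence $h_no\to\eta$ and $h_n^{-1}o\to\eta$. So $\eta$ is parabolic, and so is its translate $\xi$. ∎

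The next lemma is a version of the fact that a tree has no more branch points than leaves. The proof is the greedy ordering familiar from the construction of net trees [HaM].

**Lemma 3.2.** *Let $K\subseteq X$ be finite, and let $\xi\in Z$. The centres of $(y,y',\xi)$, for $y,y'\in K$, all lie within a distance depending only on $X$ of some set of at most $2|K|$ vertices.*

*Proof.* Let $\theta$ be a Busemann function increasing towards $\xi$, which we call height. Put $t(y,y')=\frac12(\theta(y)+\theta(y')+d(y,y'))$. Up to uniform error, the rays from $y$ and $y'$ to $\xi$ come together at height $t(y,y')$, and this is the position of the centre. There is a constant $\kappa>0$ with
$$t(y,y'')\le\max\{t(y,y'),t(y',y'')\}+\kappa .$$

Enumerate $K$ as $y_1,y_2,\dots$, choosing $y_i$, for $i\ge2$, to maximise $t_i=\min_{j<i}t(y_i,y_j)$ among the remaining points. The $t_i$ are non-increasing. Let $q_i$ be a vertex at height about $t_i$ on a ray from $y_i$ to $\xi$. Our set consists of $K$ and the $q_i$.

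Let $t=t(y,y')$. If $t\le\max\{\theta(y),\theta(y')\}+3\kappa$, the centre is near $y$ or $y'$. Otherwise, let $K'$ consist of $y_1$ and those $y_i$ with $t_i>t-3\kappa$. By the greedy choice, there are $y_i,y_j\in K'$ with $t(y,y_i)\le t-3\kappa$ and $t(y',y_j)\le t-3\kappa$. (If $y\in K'$, take $y_i=y$, and likewise for $y'$.) The displayed inequality gives $i\ne j$ and $t(y_i,y_j)\le t+2\kappa$. If $i>j$, say, then $t-3\kappa<t_i\le t+2\kappa$. The centre is therefore near $q_i$. ∎

An *$R$-component* of a set $Y\subseteq X$ is a class of the equivalence relation on $Y$ generated by $d(u,u')\le R$.

**Lemma 3.3.** *Let $Y\subseteq X$ be infinite, with all its $R$-components finite, for every $R$. Suppose there is a constant $C$ such that, for each $u\in Y$, there is some $h_u\in\Lambda\Lambda^{-1}$ with $d(h_uo,u)\le C$ and with $h_u^{\pm1}Y$ in the $C$-neighbourhood of $Y$. Then $Y$ has a unique accumulation point $\xi\in Z$, this point is parabolic, and $\Lambda$ is not discrete.*

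*Proof.* Suppose $Y$ has two accumulation points. Take points of $Y$ near them, and apply $h_u$. We find a constant $M$ such that, for every $D$, there is some $R$ for which each $u\in Y$ admits $y,y'\in Y$ at distances in $[D,R]$ from $u$, with $(y|y')_u\le M$. For any $x$, one of $(x|y)_u$ and $(x|y')_u$ is at most $M+\kappa$, where $\kappa$ is a hyperbolicity constant.

We can thus construct a sequence $(u_i)$ in $Y$, with steps of length in $[D,R]$, and with $(u_{i-1}|u_{i+1})_{u_i}\le M+\kappa$. For $D$ large, such a sequence is unbounded. This contradicts the finiteness of $R$-components.

So there is just one accumulation point, $\xi$, and every $h_u$ fixes it. As $u\to\xi$, both $h_uo$ and $h_u^{-1}o$ leave every bounded set while staying a bounded distance from $Y$. Hence $\xi$ is parabolic.

Applying $h_u^{-1}$, we also see that $(y|\xi)_u\to\infty$ as $d(u,y)\to\infty$, uniformly over $u,y\in Y$. Fix $y_0\in Y$. It follows that the distance to $Y$ tends to infinity along a ray from $y_0$ to $\xi$. So there are centres of triples $(y_0,y,\xi)$, with $y\in Y$, arbitrarily far from $Y$.

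Now fix $N$. The quantities $d(h_uv,Y)$ and $d(v,Y)$ are bounded by affine functions of each other, uniformly in $u$ and $v$. Choose centres $v_i$ of $(y_0,y_i,\xi)$, for $i=1,\dots,N$, with $d(v_i,Y)$ increasing so fast that $h_uv_i$ and $h_{u'}v_j$ are far apart whenever $i\ne j$. Choose $R$ so that $d(h_uy_i,u)+C\le R$ for all $u\in Y$ and $0\le i\le N$. Let $K$ be an $R$-component of $Y$.

For $u\in K$, each $h_uv_i$ is near a centre of $(y,y',\xi)$ with $y,y'\in K$. It is thus near a point of the set $Q$ given by Lemma 3.2. Here "near" does not depend on $N$. By the choice of the $v_i$, different indices $i$ use disjoint subsets of $Q$. Some $i$ therefore uses at most $2|K|/N$ points, and some $v\in Q$ is near $h_uv_i$ for at least $N/2$ values of $u$.

The corresponding elements $g_v^{-1}h_ug_{v_i}$ move $o$ a distance bounded independently of $N$. Since $u\mapsto h_u$ is boundedly many to one, $\Lambda$ is not discrete. ∎

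## 4 Finite intervals

We first deal with the case in which the cut points are discretely arranged.

**Proposition 4.1.** *Suppose $I(\alpha,\beta)$ is finite for all states $\alpha,\beta$. Then every cut point is a cusp, and $\Lambda$ is not discrete.*

*Proof.* Say that a cut point *separates* two states if some half at that point carries just one of them. The cut points separating $\alpha$ and $\beta$ are those of $I(\alpha,\beta)$, together with at most two others. Every cut point separates some pair of states, so there are only countably many cut points.

Fix a cut point $p$. Let $Y$ be the union of the sets $W_{k_1}(A,A^*)$, over all halves $A$ at $p$. By Lemma 2.4(2), $\{g_u^{-1}p : u\in Y\}$ is finite. By Lemma 3.1, it is enough to derive a contradiction from the assumption that $|Y\cap B(o,r)|\le Cr$ for all $r\ge1$.

Let $A$ be a half at $p$. A geodesic from a point of $A\setminus\{p\}$ to a point of $A^*\setminus\{p\}$ crosses $\delta\hat A$ an odd number of times. Partition $\delta\hat A$ by the equivalence relation generated by lying in a common triangle. Each class is a cocycle, so by Lemma 1.1 some class is infinite. The endpoints in $\hat A$ of its edges span an infinite connected subgraph
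$$Y_A\subseteq\hat A\cap W_{k_1}(A,A^*).$$

If halves $A_1,\dots,A_n$ meet pairwise only in $p$, then the graphs $Y_{A_i}$ are disjoint, and so $n\le C$. It follows that there are only finitely many halves at $p$. Fix one, $A$. Then $g_u^{-1}A$ takes only finitely many values for $u\in Y_A$.

For some fixed $l$, the set $g_u^{-1}Y_A$ lies in $W_l(g_u^{-1}A,g_u^{-1}A^*)$, which accumulates only at $g_u^{-1}p$. Therefore $(u'|p)_u\to\infty$ as $d(u,u')\to\infty$, uniformly over $u,u'\in Y_A$. Given $M$, there is thus some $D$ such that, if $u,u',u''\in Y_A$ and $u$ is at distance at least $D$ from $u'$ and $u''$, then $d(u,[u',u''])\ge M$.

Fix $u'\in Y_A$. For large $r$, take a simple path in $Y_A\cap B(u',r)$ from $u'$ to a vertex $u''$ at distance $r$. Its length is at most $Cr+O(1)$. Outside the $D$-neighbourhoods of its endpoints, it stays at distance at least $M$ from $[u',u'']$. There, any subpath of length $M/2$ projects to a subset of $[u',u'']$ of diameter at most a constant $c=c(X)$. So the length is at least $Mr/2c-O(1)$. This is a contradiction if $M>2cC$. ∎

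## 5 Dense intervals

A *dense interval* is an interval $J=[p,q]$, with $p<q$, in some $I(\alpha,\beta)$, such that between any two points of $J$ there is a third. Let $\hat J$ be its Dedekind completion. We project the states to $\hat J$ by setting
$$\pi(\omega)=\sup\big(\{p\}\cup\{r\in J:\omega>r\}\big).$$
By Lemma 2.3, for $r\in J$ we have
$$\pi(\omega)<r\ \Rightarrow\ \omega<r\ \Rightarrow\ \pi(\omega)\le r,$$
and likewise with the inequalities reversed.

For $s<t$ in $\hat J$, write $W_k(s,t)=W_k(\{\pi<s\},\{\pi>t\})$. This is finite, since there are two points of $J$ between $s$ and $t$.

**Lemma 5.1.** *Let $s<s'$ lie in $J$, and suppose $\omega_1<s<\omega_2<s'<\omega_3$. Let $E,E'$ be distinct branches at any cut point $r$, with $E$ carrying $\omega_1$, and $E'$ carrying $\omega_2$ and $\omega_3$. Then either $E_s^+\subseteq E'$, or else $r\in J$, $E=E_r^-$ and $E'=E_r^+$.*

*Proof.* By Lemma 2.1, a branch at a cut point $c$ lies in a single branch at $r$, unless it contains $r$ and $c\ne r$. Now $E_{s'}^-$ carries both $\omega_1$ and $\omega_2$, so $r\in E_{s'}^-\setminus\{s'\}$. Thus $E_{s'}^+$ lies in a branch at $r$, which must be $E'$.

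If $E_s^+$ lies in a branch at $r$, this is again $E'$. If not, then $r\in E_s^+\setminus\{s\}$, and so $E_s^-\subseteq E$. In that case, $E$ carries $\alpha$ and $E'$ carries $\beta$, so $r\in I(\alpha,\beta)$ and $s<r<s'$. ∎

The next lemma says that, when $W_k(s,t)$ is large, at most one value in $[s,t]$ can be seen from any of its points.

**Lemma 5.2.** *For each $k$, there is a constant $N(k)$, independent of $J$, such that if $\operatorname{diam}W_k(s,t)>N(k)$ and $u\in W_k(s,t)$, then $\pi(S_k(u))\cap[s,t]$ has at most one element.*

*Proof.* Suppose that $S_k(u)$ contains states with
$$\pi(\omega_1)<s\le\pi(\omega_2)<\pi(\omega_3)\le t<\pi(\omega_4).$$
Let $\Theta$ be the set of cut points, $r$, at which one branch, $E_r$, carries $\omega_1,\omega_2$, and another, $E_r'$, carries $\omega_3,\omega_4$. It includes all points of $J$ strictly between $\pi(\omega_2)$ and $\pi(\omega_3)$.

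Let $r\in\Theta$. Apply Lemma 5.1 to $\omega_1,\omega_3,\omega_4$, taking the first of the two points of $J$ between $\pi(\omega_1)$ and $\pi(\omega_2)$. The first alternative is excluded by $\omega_2$. So $r\in J$, $E_r=E_r^-$ and $E_r'=E_r^+$, and hence $s\le r\le t$. Thus $E_r$ carries every state with $\pi<s$, and $E'_r$ carries every state with $\pi>t$.

There are $r,r'\in\Theta$ with $E_r\cap E'_{r'}=\emptyset$, and for any such pair $W_k(s,t)\subseteq W_k(E_r,E'_{r'})$. The set $\Theta$ and these branches are defined by the four states alone. By Lemma 2.4(2), $g_u^{-1}(\omega_1,\dots,\omega_4)$ takes only finitely many values, and we choose one pair for each value. Now (C) bounds the diameter of $W_k(s,t)$. ∎

We call $\tau=(\omega_1,\omega_2,\omega_3)$ a *fork* if $\pi(\omega_1)<\pi(\omega_2)<\pi(\omega_3)$ for some dense interval. Putting $b=\pi(\omega_2)$, we partition the states as
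$$D^-=\{\pi<b\},\qquad D^0=\{\pi=b\},\qquad D^+=\{\pi>b\}.$$

**Lemma 5.3.** *This partition depends only on $\tau$, and does so $\Gamma$-equivariantly.*

*Proof.* We claim that $\omega\in D^-$ if and only if there are at least two cut points at which one branch carries $\omega,\omega_1$ and another carries $\omega_2,\omega_3$.

If $\omega\in D^-$, all points of $J$ just below $b$ have this property. Conversely, let $r$ have it. By Lemma 5.1, either $\pi(\omega)\le s<b$ for some $s\in J$, or $r\in J$ and $\pi(\omega)\le r\le b$. Of two such points $r$, at most one equals $b$. This proves the claim. There is a symmetrical description of $D^+$. ∎

Let $Y_k(\tau)$ be the set of vertices $u$ such that $S_k(u)$ meets each of $D^-$, $D^0$ and $D^+$. For such a vertex, $S_k(u)$ contains a fork with the same partition as $\tau$. By Lemma 2.4(2), we get:

**(D)** For each $k$, the partition $g_u^{-1}(D^-,D^0,D^+)$ takes only finitely many values, over all forks $\tau$ and all $u\in Y_k(\tau)$.

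**Proposition 5.4.** *If some $Y_k(\tau)$ is infinite, then $Z$ has a cusp, and $\Lambda$ is not discrete.*

*Proof.* Write $Y_j=Y_j(\tau)$. By Lemma 2.4(1), there is some $k'\ge k$ such that any element of $\Lambda\Lambda^{-1}$ preserving the partition maps $Y_k$ into $Y_{k'}$. Put $Y=Y_{k'}$.

Fix $j\geq k$. For each value taken by $g_u^{-1}(D^-,D^0,D^+)$ on $Y_j$, choose one vertex of $Y_j$ giving that value. For $u\in Y_j$, let $u'$ be the chosen vertex with the same value, and put $h_u=g_ug_{u'}^{-1}$. This preserves the partition. By (D), there are finitely many $u'$, so $d(h_uo,u)$ is bounded. Applying $h_u$ to a fixed point of $Y_k$ shows that $Y_j$ lies in a bounded neighbourhood of $Y$.

Now take $j=k'$. The sets $h_u^{\pm1}Y$ all lie in one $Y_{j'}$, and so in a bounded neighbourhood of $Y$. This gives the second hypothesis of Lemma 3.3.

To check the first, take any $R$. Choose $l\geq k'$ so that $S_{k'}(u')\subseteq S_l(u)$ whenever $d(u,u')\le R$. As $s<b<t$ approach $b$, the finite sets $Y\cap W_{k'}(s,t)$ increase to $Y$. Eventually, therefore, $\operatorname{diam}W_l(s,t)>N(l)$.

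For such $s,t$, let $u\in Y\cap W_{k'}(s,t)$, and let $u'\in Y$ be within $R$ of $u$. By Lemma 5.2, the only element of $\pi(S_l(u))\cap[s,t]$ is $b$. The states of $S_{k'}(u')$ in $D^-$ and $D^+$ thus have $\pi<s$ and $\pi>t$ respectively, so $u'\in W_{k'}(s,t)$. Hence $Y\cap W_{k'}(s,t)$ is a union of $R$-components of $Y$, and all $R$-components are finite.

By Lemma 3.3, $\Lambda$ is not discrete, and $Y$ accumulates at a single point $\xi$, which is parabolic. This is the unique accumulation point of $Y_j(\tau)$ for all large $j$. So it depends equivariantly on $\tau$, and has countable orbit by Lemma 2.2. ∎

## 6 Global cut points

We now show that the two cases already considered are the only ones.

**Proposition 6.1.** *Suppose $Z$ has at least two cut points, and some $I(\alpha,\beta)$ is infinite. Then $Y_k(\tau)$ is infinite for some fork $\tau$ and some $k$.*

*Proof.* Interchanging $\alpha$ and $\beta$ if necessary, take an increasing sequence $(p_n)$ in $I(\alpha,\beta)$. Write $J_n=[p_n,p_{n+1}]$ and $W^n=W_{k_1}(E^-_{p_n},E^+_{p_{n+1}})$.

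*Step 1: a transverse geodesic.* Write $\alpha=g\omega_0$. Two of the points $gx_i$ lie in $E^-_{p_n}$, and at least one of the corresponding halves $gT_i$ misses $p_n$, and so lies in $E_{p_n}^-$. The same applies to $\beta$. After passing to a subsequence, there are halves $T,T'$ with $T\subseteq E^-_{p_n}$ and $T'\subseteq E^+_{p_n}$ for all $n$. Let $\lambda$ be a geodesic from an interior point of $T$ to an interior point of $T'$.

Fix $k$. By Lemma 2.4(3), all states of $S_k(v)$ are carried by $T$ when $v$ is far along one end of $\lambda$, and by $T'$ when it is far along the other. The remaining vertices of $\lambda$ contribute finitely many states. By Lemma 2.3, any state is either less than $p_n$ for all large $n$, or greater than $p_n$ for all $n$. So, for each $k$, the following holds for all large $n$:

$$\text{if } v\in\lambda \text{ and } \omega\in S_k(v), \text{ then } \omega<p_n \text{ or } \omega>p_{n+1}.\tag{$*$}$$

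Let $U=\{u: m(u)<p_n\text{ for some }n\}$. This contains one end of $\lambda$ and misses the other, so $\delta U$ is infinite. The endpoints of any edge of $\delta U$ lie in $W^n$ for all large $n$. Therefore $\operatorname{diam}W^n\to\infty$.

*Step 2: $J_n$ is dense for large $n$.* Suppose $r<r'$ are adjacent in $J_n$, and that $(*)$ holds for $k_1$. Let $F$ be the set of edges $uu'$ with $m(u)<r$ and $m(u')>r'$. This is finite, and $\lambda$ crosses it an odd number of times. By Lemma 1.1, it is not a cocycle. So there is a triangle, with a vertex $u$, whose vertices have states $\omega_1<r$, $\omega_3>r'$, and $\omega_2$ satisfying neither inequality.

The points $r,r'$ belong to $I(\omega_1,\omega_3)$, with the same branches. They are adjacent there too, since a point between them would have branches containing $E_r^-$ and $E_{r'}^+$, and so would lie in $I(\alpha,\beta)$. By Lemma 2.3, $I(\omega_1,\omega_3)$ has at most two adjacent pairs $r<r'$ for which $\omega_2$ is neither less than $r$ nor greater than $r'$.

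Thus $g_u^{-1}(E_r^-,E_{r'}^+)$ lies in a finite set independent of $n$. By (C), the diameter of $W_{k_1}(E_r^-,E_{r'}^+)$ is bounded independently of $n$. Since this set contains $W^n$, it follows that $n$ is bounded.

*Step 3: the clusters.* Suppose, for contradiction, that every $Y_k(\tau)$ is finite. By (D) and Lemma 2.4(1), the sets $Y_{k_1}(\tau)$ have diameter at most some constant $D$. Let $R$ be given by Lemma 1.2. Choose $k_2\ge k_1$ so that $m(v)\in S_{k_2}(u)$ whenever $d(u,v)\le R$.

Fix $n$ so that $J=J_n$ is dense, $(*)$ holds for $k_2$, and $\operatorname{diam}W^n>N(k_2)$. Take $p_n<s<t<p_{n+1}$ in $\hat J$, so that $W^n\subseteq W_{k_2}(s,t)$. Abbreviate $\pi(m(u))$ to $\pi(u)$. For $b\in[s,t]$, put
$$F=\{uu':\pi(u)<s,\ \pi(u')>t\},\qquad C_b=\{uu':\pi(u)<b<\pi(u')\},$$
where $uu'$ ranges over edges. The cochain $F$ is finite, and $\lambda$ crosses it an odd number of times.

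The cocycle $z_b=\delta C_b$ consists of the triangles whose vertices have $\pi$ respectively less than, equal to, and greater than $b$. If it is non-empty, all these vertices lie in $Y_{k_1}(\tau)$ for one fork $\tau$. Similarly, $\delta F$ consists of the triangles with one vertex below $s$, one above $t$, and a middle vertex with $\pi$ in $[s,t]$.

Let $b_1<\dots<b_\nu$ be the values of $\pi$ at these middle vertices, and choose a middle vertex $u_i$ for each. Then $z_{b_i}$ is supported in $B(u_i,D)$. By Lemma 5.2, $\pi$ takes no value in $[s,t]$ other than $b_i$ on that ball. Hence $z_{b_i}\subseteq\delta F$, and
$$\delta F=z_{b_1}+\dots+z_{b_\nu}.$$

*Step 4: each cluster is the coboundary of a finite cochain.* By the last equation, $F+\sum_jC_{b_j}=\delta f$ for some function $f$ on the vertices. Fix $i<\nu$. Choose $r',r,r''\in J$ with $b_i<r'<r<r''<b_{i+1}$, and a half $A$ at $r$ with $E_r^-\subseteq A$ and $E_r^+\subseteq A^*$.

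By Lemma 2.4(3), for $j\le i$ the cochain $C_{b_j}$ accumulates only in $E^-_{r'}\subseteq A\setminus\{r\}$. For $j>i$, it accumulates only in $E^+_{r''}\subseteq A^*\setminus\{r\}$. In particular, $\delta f$ vanishes near $r$. A geodesic between two vertices near $r$ stays near $r$, so $f$ is constant near $r$. We can suppose this constant is $0$.

Let $f'$ equal $f$ on $\hat A$ and $0$ elsewhere, and compare $\delta f'$ with $\sum_{j\le i}C_{b_j}$. Near a point of $A\setminus\{r\}$, both equal $\delta f$. Near any point of $A^*$, both vanish. By compactness, they differ on only finitely many edges. Hence $z_{b_1}+\dots+z_{b_i}$ is the coboundary of a finite cochain. This also holds for $i=\nu$, and so it holds for each $z_{b_i}$ separately.

By Lemma 1.2, $z_{b_i}=\delta\phi_i$ with $\phi_i$ supported in $B(u_i,R)$. By $(*)$ and the choice of $k_2$, these balls miss $\lambda$. So $F+\sum_i\phi_i$ is a finite cocycle which $\lambda$ crosses an odd number of times. This contradicts Lemma 1.1. ∎

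Assembling the cases, we obtain:

**Theorem 6.2.** *Let $X$ be a quasi-cobounded proper geodesic hyperbolic space whose boundary is connected and has a global cut point. Then $\partial X$ has a cusp, and no cobounded family on $X$ is discrete.*

*Proof.* Let $\Lambda$ be any cobounded family. If there is just one cut point, it is fixed by $\Gamma$. Since $Z$ is infinite, $X$ has superlinear growth, and Lemma 3.1 applies with $Y=X$. Otherwise, either Proposition 4.1 applies, or Propositions 6.1 and 5.4 do. ∎

## 7 Local connectedness

Let $\varrho$ be a visual metric on $Z$, based at $o$. Recall that $Z$ is *linearly connected* if there is a constant $L$ such that any two points $x,y$ lie in a connected set of diameter at most $L\varrho(x,y)$. This implies local connectedness. For groups, the following is due to Bestvina and Mess [BeM] and Bonk and Kleiner [BoK]. We adapt their argument.

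**Proposition 7.1.** *If $Z$ has no global cut point, then it is linearly connected.*

*Proof.* We claim that there is some $N$ such that any $x\ne y$ are joined by a chain of at most $N$ steps, each of length at most $\varrho(x,y)/2$. Given this, repeated subdivision converges to a path from $x$ to $y$ of diameter at most $4N\varrho(x,y)$.

Suppose that pairs $x_j,y_j$ require more and more steps. As $Z$ is a continuum, $\varrho(x_j,y_j)\to0$. Let $u_j$ be a centre of $(o,x_j,y_j)$, and write $g_j=g_{u_j}$. Passing to a subsequence, $g_j^{-1}x_j$, $g_j^{-1}y_j$ and $g_j^{-1}o$ converge to three distinct points $x,y,a\in Z$.

Let $z\in Z\setminus\{a\}$. For $z',z''$ near $z$ and $j$ large, $(o|g_jz')_{u_j}$ and $(o|g_jz'')_{u_j}$ are bounded. By shrinking the neighbourhood of $z$, we can make $(g_jz'|g_jz'')_{u_j}$ as large as we wish. Up to bounded error,
$$(g_jz'|g_jz'')_o=d(o,u_j)+(g_jz'|g_jz'')_{u_j}-(o|g_jz')_{u_j}-(o|g_jz'')_{u_j},$$
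while $(x_j|y_j)_o=d(o,u_j)$. So $z$ has an open neighbourhood $U_z$ with $\operatorname{diam}g_jU_z\le\varrho(x_j,y_j)/2$ for all large $j$.

Since $Z\setminus\{a\}$ is connected, some finite chain of the sets $U_z$ joins $x$ to $y$. Its image under $g_j$ joins $x_j$ to $y_j$ for all large $j$, a contradiction. ∎

Recall that an *approximate group* is a symmetric subset, $\Lambda$, of a group, containing the identity, with $\Lambda^2\subseteq\Lambda F$ for some finite set $F$. Suppose $\Lambda$ is countable, and give the group $\Lambda^\infty$ which it generates a proper left-invariant metric. Then $\Lambda$ is *hyperbolic* if it is coarsely equivalent to a proper geodesic hyperbolic space $X$, and its boundary is by definition $\partial X$ (see [CHT]).

Each $\Lambda^n$ lies in a bounded neighbourhood of $\Lambda$. Left multiplication by an element of $\Lambda^n$, followed by projection to $\Lambda$, therefore gives a quasiisometry of $X$ with constants depending only on $n$. These maps compose correctly up to bounded error. The family given by $\Lambda$ is cobounded, and is discrete because the metric on $\Lambda^\infty$ is proper. Theorem 6.2 and Proposition 7.1 now give:

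**Theorem 7.2.** *Let $X$ be a proper geodesic hyperbolic space with non-empty connected boundary. Suppose that $X$ admits a discrete cobounded family, or that $X$ is quasi-cobounded and $\partial X$ has no cusp. Then $\partial X$ has no global cut point, and is linearly connected. In particular, this holds for the boundary of every one-ended hyperbolic approximate group.* ∎

## 8 An example

In this final section, we show that quasi-coboundedness alone does not suffice. The construction combines the nested horoballs of a millefeuille space with a punctured torus.

**Theorem 8.1.** *For every $\epsilon>0$, there is a proper CAT$(-1)$ space $X$ on which the $(1+\epsilon)$-bilipschitz homeomorphisms form a cobounded family, such that $\partial X$ is connected, is not locally connected, and has a dense set of global cut points.*

*Proof.* Let $\Pi$ be the upper half-plane, with the marked horoballs $B_n=\{y\ge e^n\}$, for $n\in\mathbb Z$, and horocycles $L_n=\{y=e^n\}$. Let $\Pi'$ be the universal cover of a finite-area once-punctured torus, with covering group $G$. Mark the horoballs of $\Pi'$ lying over a cusp neighbourhood of boundary length $\ell$, and let $N$ be the complement of their interiors. We take $\ell<\epsilon/e$, and so small that the marked horoballs are more than distance $2$ apart.

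Start with a copy of $\Pi$. Glue a new copy of $\Pi'$ to each $B_n$, along one of its marked horoballs, by an orientation-preserving isometry. To each unused marked horoball of these planes, glue a new copy of $\Pi$ along $B_0$ in the same way. Continue until every marked horoball of every plane has been used exactly once.

Each step glues along a complete convex set. By Reshetnyak's theorem [BrH, II.11.1], the resulting space, $X$, is CAT$(-1)$, and all the planes are convex in it. Equivalently, $X$ is a tree of *pieces*, which are copies of $\Pi$ and $N$ glued along horocycles. The marked horocycles in each piece are uniformly separated and locally finite, so $X$ is proper.

*Homogeneity.* Any orientation-preserving isometry between marked horocycles of two copies of $\Pi$ extends to an isometry of those copies which permutes the marked horocycles.

There is a similar statement for $N$. Choose coordinates in which a marked horoball is $\{y\ge1\}$. For $|s|\le\ell$, the shear
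$$(x,y)\mapsto(x+s(1+\log y),\,y),\qquad e^{-1}\le y\le 1,$$
extends by the identity to a $(1+e\ell)$-bilipschitz homeomorphism of $N$. It translates one boundary horocycle by $s$ and fixes the others pointwise. Now compose with elements of $G$. We see that any orientation-preserving isometry between boundary horocycles of two copies of $N$ extends to a $(1+\epsilon)$-bilipschitz homeomorphism of those copies. This extension is an orientation-preserving isometry on every boundary horocycle.

Working outwards through the tree of pieces, any orientation-preserving isometry between marked horocycles of $X$ therefore extends to a homeomorphism of $X$ which is $(1+\epsilon)$-bilipschitz on each piece. Since $X$ is a length space, it is globally $(1+\epsilon)$-bilipschitz. The marked horocycles are coarsely dense, so these maps form a cobounded family.

*The boundary.* The circles bounding the planes have connected union, since glued planes share an ideal point. Every point of $X$ lies a bounded distance from a copy of $\Pi'$, and the centres of marked horoballs are dense in $\partial\Pi'$. It follows that these centres are dense in $\partial X$. In particular, $\partial X$ is connected.

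Let $L$ be a marked horocycle with centre $p$. It divides $X$ into two parts, one containing the adjacent copy of $N$ and the other the adjacent copy of $\Pi$. Since $L$ accumulates only at $p$, the ideal boundaries of the two parts meet only at $p$. Each contains other points, so $p$ is a cut point.

Finally, consider the copies of $\Pi'$ glued to a given $\Pi$ along $B_n$, for $n\le0$. With $p$ removed, their circles lie in distinct components of $\partial X\setminus\{p\}$. Each of these planes contains the point $(0,1)\in\Pi$, so its circle reaches a definite visual distance from $p$. A locally connected continuum cannot have infinitely many such components. ∎

By Theorem 7.2, this space is not quasiisometric to any hyperbolic group or hyperbolic approximate group.

Proposition 4.1 shows that every cut point is a cusp whenever all the sets $I(\alpha,\beta)$ are finite. We do not know whether some $I(\alpha,\beta)$ can be infinite in a quasi-cobounded space. By Propositions 6.1 and 5.4, such a space would have to contain an infinite set of the form $Y_k(\tau)$, accumulating at a single cusp, all of whose $R$-components are finite.
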